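\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\SC}{SC}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\rank}{rank}
\newcommand{\eload}{\overline{\load}}

\title{Dynamic Effective Resistances with\\ Subpolynomial Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Effective resistance is the quantitative counterpart of connectivity. Connectivity can now be maintained under edge insertions and deletions in polylogarithmic worst-case time. For effective resistances in general graphs, the published algorithms need polynomial time per operation, and the fastest of them are amortized.

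We give a fully dynamic algorithm for $(1\pm\eps)$-approximate effective resistances in weighted graphs with \textbf{$2^{O(\log^{3/4}n)}$ worst-case time} per update and query. The time bound holds for every operation. The answers are correct with high probability against an oblivious adversary. More generally, given a vertex set $Q$ and $k$ hypothetical updates, the algorithm returns a spectral vertex sparsifier for $Q$ in time $(|Q|+k)\cdot n^{o(1)}$.

The main ingredient is an approximate Schur complement that shrinks a graph by a factor $K$, and whose response to each individual batch of updates exceeds the size bound of that batch by a factor independent of $K$.
\end{abstract}

\section{Introduction}

The effective resistance $R_G(u,v)$ measures how well two vertices are connected. It is finite exactly when they are connected, and it determines commute times, the edge marginals of random spanning trees, and the sampling probabilities of spectral sparsifiers.

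For the yes-or-no question there is by now a rich worst-case theory. Kapron, King and Mountjoy \cite{KKM13} obtained a Monte-Carlo algorithm with polylogarithmic worst-case update time. Nanongkai, Saranurak and Wulff-Nilsen \cite{NSW17} obtained a Las-Vegas algorithm with subpolynomial worst-case update time, later made deterministic \cite{CGL20}. Meierhans and Probst Gutenberg \cite{MP25} reached expected polylogarithmic worst-case time against adaptive adversaries, and with Yeh \cite{MPY26} extended this to minimum spanning trees and 2-edge connectivity. Their algorithm repeatedly shrinks the graph and tightly controls the \emph{recourse}, the number of changes that an update causes in the smaller graph. They name electrical voltages among the problems that are approached through such hierarchies, and express the hope that their techniques will lead to progress beyond connectivity.

\paragraph{The Durfee-Gao-Goranci-Peng algorithm.} Durfee, Gao, Goranci and Peng \cite{DGGP19} shrink a graph to its Schur complement on a set of terminals, which they approximate by random walks. They obtain amortized time $\tO_\eps(n^{5/6})$ on weighted graphs. This was improved to $\tO_\eps(n^{2/3})$ in \cite{CGH20}, and the generation of the walks was accelerated in \cite{BGJ22}. The approach has two limitations.
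\begin{itemize}
\item \textbf{Polynomial recourse:} If the graph shrinks by a factor $K$, a new terminal changes $\poly(K)$ walks. A hierarchy of such structures therefore has polynomial update time.
\item \textbf{Amortization:} The cost of a terminal is bounded only on average. The best worst-case bound for general graphs that we know of is $n^{6/7+o(1)}$ in expectation, for one fixed pair of vertices \cite{BBG22}.
\end{itemize}
Better bounds are known in special cases: $\tO_\eps(\sqrt n)$ worst-case time on graphs with $O(\sqrt n)$-size separators \cite{GHP18}, polylogarithmic time on graphs that remain expanders \cite{PSYZ26}, and $\tO_\eps(n^2)$ total time for partially dynamic graphs \cite{GKP26}.

\paragraph{Our Contribution.} We remove both limitations.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex graph with conductances in $[1,\poly(n)]$ that undergoes edge insertions and deletions and never has more than $m\le\poly(n)$ edges. Let $2^{-\sqrt{\log n}}\le\eps\le 1/2$. For some $\gamma=2^{O(\log^{3/4}n)}$, there is a data structure with initialization time $(n+m)\gamma$ that processes each update in worst-case time $\gamma$ and, given $u$ and $v$, returns a $(1\pm\eps)$-approximation of $R_G(u,v)$ in worst-case time $\gamma$. Against an oblivious adversary, each answer is correct with high probability.
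\end{theorem}

To our knowledge, this is the first subpolynomial worst-case bound for the problem. It follows from a statement about Schur complements, which preserve all voltages and energies on a vertex set.

\begin{theorem}\label{thm:oracle}
The same data structure supports the following query, which does not change its state. Given $Q\subseteq V$ and $k$ hypothetical edge updates that would turn $G$ into $G'$, it returns in worst-case time $(|Q|+k)\gamma$ a graph $H$ with $Q\subseteq V(H)$ such that, with high probability, $\SC(H,Q)\approx_\eps\SC(G',Q)$.
\end{theorem}

In particular, we obtain a resistance analogue of the edge-failure connectivity oracles of P\u{a}tra\c{s}cu and Thorup \cite{PT07}, with almost-linear preprocessing time and almost-linear time in the number of failures. An amortized bound would not give this. Both theorems hold with $\gamma=n^{o(1)}$ whenever $\eps\ge n^{-o(1)}$.

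Our overhead is subpolynomial, not polylogarithmic, and the algorithm is Monte-Carlo. We do not settle the question from \cite{MP25} of deterministic connectivity in polylogarithmic worst-case time.

\subsection{Overview}

\paragraph{The Hierarchy.} As in \cite{NSW17,JS21}, worst-case bounds follow once we can handle $h$ batches of updates whose sizes decrease by a factor $K=(n+m)^{1/h}$, each in time proportional to its own size. We use $h$ levels, each of which shrinks the graph by a factor $K$. The recourse $\tau$ of a level is raised to the power $h$, but its running time is paid only once. So a level may spend $\poly(K)$ time per update, as long as $\tau$ does not depend on $K$.

\paragraph{Sampling Walks by Resistance.} We start from the estimator of \cite{DGGP19}, which extends each edge by two random walks until they hit terminals. We pass such a walk to the next level with probability proportional to its \emph{importance}: its conductance times the resistance between its ends. To estimate this resistance, we cut the graph into expanders of conductance about $1/K$, in which short random walks suffice (compare \cite{LS23,PSYZ26}). We use one decomposition for each scale of edge weights.

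\paragraph{Hubs.} The cost of making $v$ a terminal is the total importance of the walks through $v$, which we call its \emph{load}. Loads can be large. Consider a spider whose $d$ legs end in terminals and whose center carries a highly conducting tail. If the tail vertices become terminals one by one, moving towards the center, each of them moves all $d$ legs. Updates can create such hubs, so after every batch we promote a few extra vertices to terminals until all loads are small. We choose them by repeatedly sampling overloaded vertices, an idea taken from the center selection of Thorup and Zwick \cite{TZ01}.

\paragraph{Charging a Batch Only for What It Touches.} A promotion cuts walks, which can create importance and call for more promotions. We must show that this feedback dies out within the budget of the current batch. By Foster's theorem, a new terminal or a removed edge increases the total importance by at most one. By the triangle inequality for resistances, no walk loses importance when it is cut. Hence the increase is also small on \emph{any subset} of the walks, in particular on those that the batch touches. A maximal inequality in the style of Doob extends this bound to all intermediate terminal sets at a logarithmic loss.

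\paragraph{Independence.} The promotions of each batch are chosen using a separate family of walks. They may overfit this family. A union bound shows that the resulting error is smaller than the \emph{next} batch, which then repairs it using its own family.

\section{Preliminaries}

\paragraph{Misc.} Throughout, $n$ is the number of vertices of the input graph. The notation $\tO$ hides factors polylogarithmic in $n$, and w.h.p.\ means with probability $1-n^{-c}$ for any prescribed constant $c$. Arithmetic on reals and drawing a random real take unit time. We write $A\approx_\eps B$ if $e^{-\eps}B\preceq A\preceq e^{\eps}B$.

\paragraph{Graphs.} Graphs are undirected and loopless, and may have parallel edges. The \emph{size} of a graph is its number of vertices and edges. Edge $e$ has conductance $w_e>0$, $\deg(v)$ is the total conductance at $v$, and $L_G$ is the Laplacian. Let $\chi_{uv}=\mathbf 1_u-\mathbf 1_v$. For connected $u\neq v$,
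\[
R_G(u,v)=\chi_{uv}^\top L_G^+\chi_{uv}=\max_y\,(y_u-y_v)^2/y^\top L_Gy .
\]
Resistances satisfy the triangle inequality and do not decrease when edges are removed.

\paragraph{Schur Complements.} For $T\subseteq V$, the Laplacian $\SC(G,T)$ is defined by letting $x^\top\SC(G,T)x$ be the minimum of $y^\top L_Gy$ over all extensions $y$ of $x\in\mathbb R^T$. This operation is transitive, preserves $\approx_\eps$ and the resistances within $T$, and commutes with adding edges within $T$.

A \emph{$T$-excursion} is a directed walk $\omega$ with at least one edge whose ends lie in $T$ and whose other vertices do not. Its weight $\mu_G(\omega)$ is the product of the conductances of its edges divided by the product of the degrees of its inner vertices, both with multiplicity. If $\omega$ has ends $u,v$, we write $\chi_\omega=\chi_{uv}$ and $R_G(\omega)=R_G(u,v)$.

\begin{fact}\label{fact:exc}
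Let $T\subseteq V$, and let the sums range over all $T$-excursions.
\begin{enumerate}
\item[(a)] $\SC(G,T)=\frac12\sum_\omega\mu_G(\omega)\chi_\omega\chi_\omega^\top$.
\item[(b)] $\frac12\sum_\omega\mu_G(\omega)R_G(\omega)$ equals $|T|$ minus the number of components that meet $T$.
\item[(c)] Let $e=(u,v)$ lie in a component that meets $T$. Run independent random walks from $u$ and $v$ until they are in $T$, and join them by $e$. Each pair of an excursion $\omega$ and a position at which it traverses $e$ from $u$ to $v$ arises with probability $\mu_G(\omega)/w_e$.
\item[(d)] Let $Z\subseteq T$ meet every component that meets $T$. If all $Z$-excursions are cut at their visits to $T$, then the occurrences of a $T$-excursion $\omega$ have total weight $\mu_G(\omega)$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (a) is the Neumann expansion of the Schur complement, see \cite{DGGP19}. Part (b), Foster's theorem, follows by multiplying (a) by $\SC(G,T)^+$ and taking the trace. For (c), multiply the transition probabilities. For (d), extend both ends of $\omega$ by random walks until they are in $Z$. An extension has weight $\mu_G(\omega)$ times its probability.
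\end{proof}

\paragraph{Expanders.} An unweighted graph is a \emph{$\phi$-expander} if every cut contains at least $\phi$ times as many edges as the smaller of the volumes of its sides. By Cheeger's inequality, the second eigenvalue of its Laplacian is then at least $\phi^2/2$.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{SW19}}]\label{thm:sw}
\begin{enumerate}
\item Given an unweighted graph with $k\le\poly(n)$ edges, one can w.h.p.\ remove $\tO(\phi k)$ edges in time $\tO(k/\phi)$ so that every component is a $\phi$-expander.\footnote{We take the logarithmic parameters of the algorithm in terms of $n$, so that the failure probability is $n^{-c}$ also for small $k$.}
\item Given access to a $\phi$-expander with $k$ edges, and $f\le\phi k/10$ edge deletions, one can find in time $\tO(f/\phi^2)$ a vertex set $P$ of volume at most $8f/\phi$ such that, after the deletions, at most $4f$ edges leave $P$ and the other vertices induce a $\phi/6$-expander.
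\end{enumerate}
\end{theorem}

\paragraph{Concentration.} If $S$ is a sum of independent variables in $[0,\delta]$, then Chernoff's bound gives, except with probability $2e^{-x/8}$,
\begin{equation}\label{eq:chernoff}
S\le 2\,\E S+\delta x\qquad\text{and}\qquad \E S\le 2S+\delta x .
\end{equation}
We also use the matrix Bernstein inequality \cite{Tro12}. Let $X_s$ be independent random $d\times d$ matrices with $0\preceq X_s\preceq\alpha B$ and $\sum_s\E X_s\preceq B$, and let $\eps\le1$. Then $-\eps B\preceq\sum_s(X_s-\E X_s)\preceq\eps B$ except with probability $2d\,e^{-\eps^2/(3\alpha)}$.

\paragraph{Dynamic Graphs.} A \emph{batch} is a list of vertex insertions, edge insertions, edge deletions and \emph{marks} of vertices. Its size is its length. The input of a data structure is always independent of that structure's random bits.

\section{Dynamic Effective Resistances via Low-Recourse Schur Complements}

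Most of this section constructs one level of the hierarchy, which we call a \emph{reducer}. Section~\ref{sec:deamort} derives the main theorems from it.

\begin{theorem}\label{thm:reducer}
Let $1\le h\le\lceil\log^{1/4}n\rceil$, $2\le K\le\poly(n)$ and $1/\poly(n)\le\eps\le1/2$. Let $G$ be a graph of size at most $M\le\poly(n)$ that undergoes up to $h$ batches, where batch $b$ has size at most $M_b:=M/K^b$ and $M_b\ge1$. Assume that all conductances lie in a known interval whose ends have ratio $2^{O(\log^2n)}$. There is a data structure that maintains an initially empty graph $H$ such that, for some $\tau=\eps^{-2}(2^h\log n)^{O(h)}$, the following holds w.h.p.
\begin{enumerate}
\item Batch $b$ is answered by a batch for $H$ of size at most $\tau M_b$ that marks the same set $Q$. Afterwards, $\SC(H,Q)\approx_\eps\SC(G,Q)$.
\item Batch $b$ takes time $M_b\poly(K\tau)$. For $b=1$, this includes the initialization.
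\item The conductances of $H$ lie in the given interval widened by a factor $\poly(n)$.
\end{enumerate}
\end{theorem}

\paragraph{Reduction to Degree Three.} Replace each initial vertex $v$ by a path that starts at $v$ and has one further vertex for each incident edge, and attach the edge there. Give the path edges conductance $W=2w_{\max}M^2/\eps$. Let $y$ be a vector on the new graph, and let $\mathcal E_v$ be its energy on the path of $v$. By Cauchy--Schwarz, $y$ deviates from $y_v$ by at most $(M\mathcal E_v/W)^{1/2}$ on this path. So an edge $e=(u,v)$ that is now attached to $u',v'$ satisfies
\[
w_e(y_u-y_v)^2\le(1+\eps)\,w_e(y_{u'}-y_{v'})^2+(1+1/\eps)\,2w_{\max}M(\mathcal E_u+\mathcal E_v)/W .
\]
Summing over the edges, the old energy is at most $1+\eps$ times the new one. Vectors that are constant on the paths have the same energy in both graphs. Hence the Schur complement onto the original vertices is $\approx_\eps L_G$, and this remains true when original edges are deleted.

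Inserted vertices and edges are kept directly in $H$. We request that the initial vertices that are marked or receive an inserted edge become terminals.

After tripling $M$ and rescaling $\eps$ and the conductances, the following task remains. The graph $G=(V,E)$ has at most $M$ vertices, at most three edges at each vertex, and conductances in $[1,2^{\tO(1)}]$. Batch $b$ contains at most $M_b$ terminal requests and edge deletions. From now on $G$ is the initial graph, and $G^b$ is the graph after batch $b$. We must maintain a set $T_b$ containing all requested vertices and a graph $H$ on $T_b$ with $L_H\approx_{O(\eps)}\SC(G^b,T_b)$.

\subsection{The Main Algorithm}

For a sufficiently large constant $C$, let
\begin{gather*}
\lambda=\tfrac12(6^hK)^{-2},\qquad \ell=\lceil CK\log n\rceil,\qquad \eta=\frac1{3K\ell},\qquad \delta=\frac1{K\log^Cn},\\
\rho=C\,16^h\eps^{-2}\log n,\qquad \sigma=\big\lceil 24\lambda^{-1}\max\{\rho,\,2\ell/\delta\}\big\rceil .
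\end{gather*}
These numbers and their inverses are at most $\poly(K\tau)$ and at most $\poly(n)$. An edge has \emph{class} $i$ if $2^i\le w_e<2^{i+1}$, so there are $\tO(1)$ classes. Let $G_i$ be the graph on $V$ formed by the edges of class at least $i$, and let $\zeta_i=\eta2^{-i}$. The data structure has four components.

\paragraph{1. Resistance estimates.} The first component is given by the following lemma, which we prove in Section~\ref{sec:estimates}. It does not depend on the other components.

\begin{lemma}\label{lem:est}
We can maintain subgraphs $G_i=A_i^0\supseteq A_i^1\supseteq\cdots$ on $V$ and functions $D_i^b$ such that w.h.p., for all $b\ge1$:
\begin{enumerate}
\item $A_i^b\subseteq G^b$, and batch $b$ removes $\tO(M_b)$ edges from these subgraphs in total.
\item If $u,v$ are connected in $A_i^b$ and $R=R_{A_i^b}(u,v)$, then $R\le2^{1-i}/\lambda$ and
\[
(R+\zeta_i)/2\le D_i^b(u,v)\le4(R+\zeta_i).
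\]
\item A value $D_i^b(u,v)$ is computed in time $\poly(K\tau)$, and batch $b$ takes time $M_b\poly(K\tau)$. For $b\ge2$, it reports a set $B_b$ of $M_b\poly(K\tau)$ vertices such that $D_i^b$ and $D_i^{b-1}$ agree on pairs outside $B_b$.
\end{enumerate}
\end{lemma}

\paragraph{2. Terminals.} Let $T_0=\emptyset$. The set $F_b$ of \emph{forced} terminals consists of the vertices requested in batch $b$ and the endpoints of all edges that batch $b$ removes from some $A_i$. The set $F_1$ also contains a random set $Z_0$ that includes each vertex independently with probability $1/K$. W.h.p., $|F_b|=\tO(M_b)$. The set $T_b$ consists of $T_{b-1}$, $F_b$, and the vertices \emph{promoted} in Section~\ref{sec:promote}. Note that every edge that has been deleted, or removed from some $A_i$, has both endpoints in $T_b$.

\paragraph{3. Samples.} A \emph{sample} $s$ rooted at a class-$i$ edge $e$ consists of two independent random walks in $G_i$, one from each endpoint of $e$. Before each step from a vertex $v$, a walk is \emph{flagged} with probability $1-\deg_{G_i}(v)/\deg_G(v)$, and it then stays flagged. An unflagged walk is thus distributed as a walk in $G$ that happens to avoid the lighter classes.

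For each walk we store a \emph{list} of the first $\ell$ distinct vertices it visits, or of its whole component of $G_i$ if that is smaller. With each listed vertex we store, as of its first visit, the flag and the number of traversals of class-$i$ edges. A \emph{family} consists of $\sigma$ independent samples for each edge of $G$. We draw independent families $\mathcal S_0,\dots,\mathcal S_h$.

Given a terminal set, the \emph{interior} of $s$ is the set of vertices that appear in one of its lists before that list's first terminal. It has at most $2\ell$ vertices and shrinks over time. If both lists contain a terminal, the walks up to these terminals, joined by $e$, form the \emph{piece} of $s$. If the piece traverses class-$i$ edges $N$ times, including the root, its conductance is
\[
c_s=\frac{w_e}{\sigma N}.
\]
The sample is \emph{active} if it has a piece and a nonempty interior. Every edge on an active piece has a non-terminal endpoint, so after batch $b$ the piece lies in $A_i^b$.

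An active sample whose piece has ends $u,v$ holds an estimate $\bar D_s$. In batch $b$, we update it as follows.
\begin{itemize}
\item \underline{If the piece is new}, that is, it was not the piece of $s$ after batch $b-1$: set $\bar D_s=D_i^b(u,v)$.
\item \underline{If the piece is old and $D_i^b(u,v)>16D_i^{b-1}(u,v)$}: set $\bar D_s=D_i^b(u,v)$. We call this a \emph{jump}.
\item \underline{Otherwise}: keep $\bar D_s$.
\end{itemize}
The \emph{importance} of $s$ after batch $b$ is $p_s^b=\max\{\eta/\sigma,\,c_s\bar D_s\}$ if $s$ is active, and $p_s^b=\eta/\sigma$ otherwise.

\paragraph{4. The output.} Each $s\in\mathcal S_0$ has an independent uniform threshold $\theta_s\in[0,1]$. After batch $b$, the graph $H$ contains
\begin{itemize}
\item every edge of $G^b$ with both endpoints in $T_b$, and
\item for every active $s\in\mathcal S_0$ whose piece is unflagged and has distinct ends, and for which $\theta_s\le\rho p_s^b$, an edge between these ends with conductance $c_s/(\rho p_s^b)$.
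\end{itemize}

\paragraph{The Invariant.} The \emph{history} up to batch $b$ consists of the input, the random bits behind Lemma~\ref{lem:est}, the set $Z_0$, and $T_1,\dots,T_b$. The promotions of batch $b$ will use only $\mathcal S_b$. So this history is independent of $\mathcal S_0$, of the thresholds, and of $\mathcal S_{b+1},\dots,\mathcal S_h$.

For a given family, let $\load_b(v)$ be the sum of $p_s^b$ over the samples whose interior contains $v$ after batch $b$, and let $\load_b(U)=\sum_{v\in U}\load_b(v)$. Let $\eload_b(U)$ be the expectation of $\load_b(U)$ for a fresh family when the history is held fixed. We will fix a number $\xi=\tO(16^h)$ and write $L_b=\xi^b$. The following invariant is proved in Section~\ref{sec:promote}.

\begin{invariant}\label{inv}
W.h.p., for every $b\ge0$ and every $U\subseteq V$, we have $\eload_b(U)\le L_b|U|+M_{b+1}$.
\end{invariant}

\subsection{Implementing the Resistance Estimates and the Samples}\label{sec:estimates}

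\begin{proof}[Proof of Lemma~\ref{lem:est}]
Fix a class $i$.

\emph{The subgraphs.} Ignoring conductances, we keep every component of $A_i^b$ a $\phi_b$-expander for $\phi_b=1/(6^{b-1}K)$. In batch $1$, we apply the deletions and then Theorem~\ref{thm:sw}(1), which removes $\tO(M/K)$ edges.

In batch $b+1$, consider a component with $k$ edges that receives $f\ge1$ deletions. If $f\le\phi_bk/10$, we find $P$ by Theorem~\ref{thm:sw}(2) and remove the edges leaving $P$. Otherwise, let $P$ be the whole component. In both cases $P$ spans $O(f/\phi_b)$ edges, and we decompose it by Theorem~\ref{thm:sw}(1) with parameter $\phi_b$. This removes $\tO(f)$ edges in time $\tO(f/\phi_b^2)$, which proves item 1.

\emph{A regularized resistance.} Write $A=A_i^b$ and $\lambda_i=2^i\lambda$. Let $\kappa=2^i\cdot56^2/(\lambda\eta^2)$, and let $\hat L$ be the Laplacian of $A$ with every conductance capped at $\kappa$. For $u\neq v$ in one component, let
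\[
d=\chi_{uv}^\top(\hat L+\lambda_iI)^{-1}\chi_{uv}.
\]
By Cheeger's inequality, all nonzero eigenvalues of $\hat L$ are at least $\lambda_i$. Since $\hat L\preceq L_A$, we get $R\le\chi_{uv}^\top\hat L^+\chi_{uv}\le\min\{2d,\,2/\lambda_i\}$.

We claim that $d\le\max\{4R,\zeta_i\}$. Suppose that $d>\zeta_i$, and let $x=(\hat L+\lambda_iI)^{-1}\chi_{uv}$. Then
\[
d=x_u-x_v=x^\top\hat Lx+\lambda_i\|x\|^2 .
\]
At most $64/(\lambda_id)$ vertices $z$ have $|x_z|>d/8$, so at most $192/(\lambda_id)$ capped edges are incident to them. By Cauchy--Schwarz, the differences of $x$ across these edges sum to at most
\[
\sqrt{192/(\lambda_id)}\cdot\sqrt{d/\kappa}\le14/\sqrt{\lambda_i\kappa}=\zeta_i/4 .
\]
Let $J\subseteq\mathbb R$ be the union of $[-d/8,d/8]$ and the intervals that $x$ spans across these edges. Then $J$ has measure at most $d/2$, and it contains the interval of every capped edge. Let $y_z=\int_0^{x_z}\mathbf 1[a\notin J]\,da$. The vector $y$ is constant across capped edges and changes by no more than $x$ across the others. Hence $y^\top L_Ay\le d$, while $y_u-y_v\ge d/2$. It follows that $R\ge d/4$.

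It therefore suffices to compute $d$ up to an additive error $\zeta_i/2$ and to let $D_i^b(u,v)$ be this estimate plus $\zeta_i$. For $u=v$, we return $\zeta_i$.

\emph{Estimating $d$.} Give each vertex three fixed slots for its edges. Consider a walk that stops before each step with probability $\alpha=\lambda_i/(\lambda_i+3\kappa)$. In a step, it picks a random slot. If the slot holds an edge $e$ of $A$, the walk crosses it with probability $\min\{w_e,\kappa\}/\kappa$. In all other cases it stays. The step matrix is $I-\hat L/(3\kappa)$, so the walk from $u$ stops at $v$ with probability $\lambda_i(\hat L+\lambda_iI)^{-1}_{uv}$.

We store $O((\eta\lambda)^{-2}\log n)$ such walks from every vertex, each with its own fixed random bits. The graphs $A_i^b$ are independent of these bits. By Hoeffding's inequality, the empirical frequencies give all these probabilities up to $\pm\eta\lambda/8$, and hence $d$ up to $\pm\zeta_i/2$.

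W.h.p., each walk has length $O(\alpha^{-1}\log n)$. As the step matrix is doubly stochastic, each vertex is w.h.p.\ visited by $\poly(K\tau)$ stored walks. In a batch, we recompute the walks that visit an endpoint of a removed edge, and put their starting vertices into $B_b$.
\end{proof}

A walk can spend a very long time on heavy edges. As in \cite{DGGP19,BGJ22}, we skip over such steps by solving linear systems.

\begin{claim}\label{clm:generate}
W.h.p., the lists of each sample are generated in time $\poly(\ell)$, and all stored counts are at most $\poly(\ell)$.
\end{claim}
\begin{proof}
Let $U$ be the set of vertices listed so far, and assume that the list is incomplete. Call a step an \emph{event} if it traverses a class-$i$ edge or leaves $U$. The next event and the flag at that time are the outcome of an absorbing Markov chain with $2|U|$ transient states. We sample them by Gaussian elimination.

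Every $v\in U$ has a path of at most $|U|$ edges in $G_i$ to $V\setminus U$, so its resistance to $V\setminus U$ is at most $|U|2^{-i}$. From any starting vertex, the expected number of visits to $v$ before leaving $U$ is therefore at most $\deg_{G_i}(v)|U|2^{-i}$. So each class-$i$ edge at $v$ is traversed from $v$ at most $2|U|$ times in expectation, and $U$ is left after $O(\ell^2)$ events in expectation. Applying Markov's inequality repeatedly, $O(\ell^2\log n)$ events suffice w.h.p.
\end{proof}

Call a sample \emph{cut off} if one of its lists has $\ell$ vertices and misses $Z_0$. A fixed set of $\ell$ vertices misses $Z_0$ with probability at most $n^{-C}$. By Markov's inequality, w.h.p.\ over $Z_0$, the expected number of cut-off samples in a fresh family is at most $n^{-C/2}$. From now on we assume this, as well as the conclusions of Lemma~\ref{lem:est}. For a sample that is not cut off, storing longer lists would not change its piece after any batch.

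\begin{claim}\label{clm:imp}
Every importance is at most $\min\{1/\rho,\,\delta/(2\ell)\}$. For a sample $s$ of class $i$ that is active after batch $b$, let $R^a$ be the resistance in $A_i^a$ between the ends of its current piece.
\begin{enumerate}
\item We have $c_sR^b\le2\cdot16^hp_s^b$.
\item If $s$ jumps in batch $b$, then $\bar D_s$ increases, and its new value is at most $8(R^b-R^{b-1})$.
\end{enumerate}
Both items, and the bound $1/\rho$, remain true for lists of unbounded length.
\end{claim}
\begin{proof}
We have $c_s<2^{i+1}/\sigma$ and $\bar D_s\le4(2^{1-i}/\lambda+\zeta_i)$. So importances are at most $24/(\lambda\sigma)$, and the first statement follows from the choice of $\sigma$.

Let $D^a$ be the value of $D_i^a$ on the ends of the piece. Since $\bar D_s$ was last set, this value has grown by at most a factor $16$ per batch. Hence $R^b\le2D^b\le2\cdot16^h\bar D_s$, which is item 1.

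In a jump, $4(R^b+\zeta_i)\ge D^b>8(R^{b-1}+\zeta_i)$. The old value of $\bar D_s$ is at most $4(R^{b-1}+\zeta_i)$, because resistances only increase. Moreover, $R^b-R^{b-1}>(R^b+\zeta_i)/2\ge D^b/8$.
\end{proof}

\subsection{Bounding the Effect of a Batch}

Fix the history up to batch $b-1$, and a chain $T^{(0)}\subseteq\dots\subseteq T^{(k)}=T'$ with $T_{b-1}\cup F_b\subseteq T^{(0)}$. Let $P_s$ be the maximum of $p_s^{b-1}$ and the importances that $s$ would receive if batch $b$ ended with one of the sets in the chain. We call $s$ \emph{touched} if its interior after batch $b-1$ meets $T'$. We call it \emph{affected} if it is touched or $P_s>p_s^{b-1}$. The next lemma is the core of the analysis.

\begin{lemma}\label{lem:key}
Assume that Invariant~\ref{inv} holds for $b-1$, and let $t=|T'\setminus T_{b-1}|$. For a fresh family,
\[
\E\sum_{s\text{ affected}}P_s\le\tO(16^h)\cdot L_{b-1}(t+M_b).
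\]
\end{lemma}
\begin{proof}
Let $T=T_{b-1}$ and $\Lambda=L_{b-1}t+M_b$. By the invariant,
\begin{equation}\label{eq:touched}
\E\sum_{s\text{ touched}}p_s^{b-1}\le\eload_{b-1}(T'\setminus T)\le\Lambda .
\end{equation}
Fix a class $i$. Write $A=A_i^{b-1}$, $A'=A_i^b$, $\zeta=\zeta_i$ and $\mu=\mu_A$, and let $y=\tO(M_b)$ be the number of edges of $A$ that are not in $A'$. It suffices to bound the contribution of class $i$ by $\tO(16^h)(\Lambda+t+y)$.

\emph{Parents.} For each component of $A$ that meets $T'$ but not $T$, choose one of its vertices from the first set of the chain that meets it. Let $Z$ consist of $T$ and the chosen vertices. We call the $Z$-excursions of $A$ \emph{parents}. A \emph{root position} of a parent is a position at which it traverses a class-$i$ edge. For a parent or a stretch $I$ of it, let $N(I)$ be the number of its root positions.

An affected sample $s$ is rooted at an edge $e_s$ of $A$ in a component that meets $T'$, and we consider only samples with such roots. Outside $T$, the graphs $G_i$ and $A$ have the same incident edges. So following the two walks of $s$ until they are in $Z$ yields a parent $\omega_s$ with a root position $j_s$. By the choice of $Z$, any piece of $s$ for a set in the chain is the stretch of $\omega_s$ around $j_s$ between consecutive visits to that set. By Fact~\ref{fact:exc}(c), every $f\ge0$ that is invariant under reversing the parent satisfies
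\begin{equation}\label{eq:roots}
\E\sum_s\frac{w_{e_s}}{\sigma}f(\omega_s,j_s)=\frac12\sum_\omega\mu(\omega)\sum_{j\text{ root position}}f(\omega,j).
\end{equation}

\emph{Lengths.} Cut the parents at their visits to $T'$ into \emph{segments}. A segment either lies in $A'$ or is a single edge $e$ removed in this batch. Its \emph{length} is the resistance in $A'$ between its ends in the first case, and $1/w_e$ in the second. For a stretch $I$ made of segments, let $\nu(I)$ be their total length. The triangle inequality gives
\begin{equation}\label{eq:triangle}
R_A(\omega)\le\nu(\omega)\ \text{ for every parent }\omega,\qquad R_{A'}(I)\le\nu(I)\ \text{ if $I$ lies in $A'$}.
\end{equation}
Let $c$ and $c'$ be the numbers of components of $A$ and $A'$ that meet $T'$, so $c\le c'$. Fact~\ref{fact:exc}(d), followed by Fact~\ref{fact:exc}(b) for $A'$, gives $\frac12\sum_\omega\mu(\omega)\nu(\omega)\le|T'|-c'+y$. Fact~\ref{fact:exc}(b) for $A$ gives $\frac12\sum_\omega\mu(\omega)R_A(\omega)=|Z|-c$. Subtracting,
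\begin{equation}\label{eq:excess}
\frac12\sum_\omega\mu(\omega)\big(\nu(\omega)-R_A(\omega)\big)\le t+y .
\end{equation}
All terms are nonnegative by \eqref{eq:triangle}, so the bound also holds for any subset of the parents.

By Claim~\ref{clm:imp}(2), an affected sample that is not touched has $P_s=c_s\bar D_s$ for the value $\bar D_s$ set by a jump. For a touched sample, $P_s$ is at most $p_s^{b-1}$, plus such a jump value, plus the largest value $c_s\bar D_s$ of a new piece. In view of \eqref{eq:touched}, it remains to bound these two kinds of values.

\emph{Jumps.} If $s$ jumps, then its piece is $\omega_s$ and lies in $A'$. By Claim~\ref{clm:imp}(2) and \eqref{eq:triangle}, its value is at most
\[
8\,\frac{w_{e_s}}{\sigma}\cdot\frac{\nu(\omega_s)-R_A(\omega_s)}{N(\omega_s)} .
\]
By \eqref{eq:roots} and \eqref{eq:excess}, the expected sum of these values is at most $8(t+y)$.

\emph{New pieces.} Let $\Omega$ be the set of parents that have a root position and visit $T'\setminus T$. A sample with a new piece is touched, and its parent is in $\Omega$. For $\omega\in\Omega$, consider the stretches that lie in $A'$ and run between consecutive visits to some set of the chain. Any two of them are nested or have no edge position in common. Let $g(\omega,j)$ be the maximum of $R_{A'}(I)/N(I)$ over these stretches $I$ containing $j$, or $0$ if there is none. By Lemma~\ref{lem:est}, $g\le2^{1-i}/\lambda$.

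For any $a>0$, the positions with $g>a$ are covered by the maximal stretches that satisfy $R_{A'}(I)>aN(I)$. These stretches are disjoint. By \eqref{eq:triangle}, there are thus at most $\nu(\omega)/a$ such positions. Summing over the $O(\log n)$ relevant values $a=\zeta,2\zeta,4\zeta,\dots$ gives
\[
\sum_j\big(g(\omega,j)-\zeta\big)^+\le O(\log n)\,\nu(\omega).
\]
The value of a new piece of $s$ is at most
\[
4\,\frac{w_{e_s}}{\sigma}\big(g(\omega_s,j_s)+\zeta\big)\le4\,\frac{w_{e_s}}{\sigma}\big(g(\omega_s,j_s)-\zeta\big)^++16\,p_s^{b-1},
\]
where we used $w_{e_s}\zeta\le2\eta$. By \eqref{eq:touched}, \eqref{eq:roots} and \eqref{eq:excess}, the expected total is at most
\[
16\Lambda+O(\log n)\sum_{\omega\in\Omega}\mu(\omega)\nu(\omega)\le16\Lambda+O(\log n)\Big(t+y+\sum_{\omega\in\Omega}\mu(\omega)R_A(\omega)\Big).
\]

We finally bound the last sum. A parent in a component that misses $T$ has equal ends and contributes nothing. This covers all parents if $b=1$. Any other parent in $\Omega$ is a $T$-excursion with an inner vertex in $T'\setminus T$. A sample with such a parent is either cut off, or it is touched and had this parent as its active piece after batch $b-1$. In the second case, $c_sR_A(\omega_s)\le2\cdot16^hp_s^{b-1}$ by Claim~\ref{clm:imp}(1). In the first case, $w_{e_s}R_A(\omega_s)/\sigma\le1$ by Lemma~\ref{lem:est}. Applying \eqref{eq:roots} with $f=R_A(\omega)/N(\omega)$ on $\Omega$, and then \eqref{eq:touched}, the sum is at most $4\cdot16^h\Lambda+1$.
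\end{proof}

\subsection{Implementing the Promotion of Terminals}\label{sec:promote}

\paragraph{The promotion procedure.} Batch $b$ uses the family $\mathcal S_b$. Let
\[
q^*=\lceil\log_2\ell\rceil,\qquad\pi_q=\min\{1,2^q/\ell\},\qquad\Theta=L_b/(2q^*+3).
\]
We start from the terminal set $T_{b-1}\cup F_b$ and add vertices one at a time. This produces a chain, and we maintain the values $P_s$ for the chain so far. Let $z(v)$ be the sum of $P_s$ over all $s\in\mathcal S_b$ whose current interior contains $v$.

All vertices start with rank $0$. A non-terminal $v$ is a \emph{violator} if $z(v)>(\rank(v)+2)\Theta$. While there is a violator, we do the following.
\begin{enumerate}
\item Choose a violator $v$ of lowest rank, and raise its rank by one.
\item With probability $\pi_{\rank(v)}$, promote $v$ to a terminal.
\end{enumerate}
The final terminal set is $T_b$. Since $\pi_{q^*}=1$, non-terminals have rank less than $q^*$. So the procedure stops, and at that point, for all $v$,
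\begin{equation}\label{eq:end}
\load_b(v)\le z(v)\le(q^*+1)\Theta\qquad\text{in }\mathcal S_b .
\end{equation}

\paragraph{Analysis.} In the next two claims, we assume Invariant~\ref{inv} for $b-1$.

\begin{claim}\label{clm:emp}
W.h.p., each of $\mathcal S_0,\mathcal S_b,\dots,\mathcal S_h$ satisfies $\load_{b-1}(U)\le3L_{b-1}|U|+2M_b$ for all $U\subseteq V$.
\end{claim}
\begin{proof}
These families are independent of the history up to batch $b-1$. A sample contributes at most $\delta$ to $\load_{b-1}(U)$, by Claim~\ref{clm:imp}. Apply \eqref{eq:chernoff} with $x=O(|U|\log n)$, so that $\delta x\le|U|$, and take a union bound over $U$.
\end{proof}

\begin{claim}\label{clm:promote}
For a sufficiently large $\xi=\tO(16^h)$, the procedure w.h.p.\ promotes $\tO(M_b)$ vertices and runs for $\tO(\ell M_b)$ iterations.
\end{claim}
\begin{proof}
Consider the execution up to any moment, and let $t'$ be the number of promotions so far.

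\emph{Old and new mass.} Let $U_0=\{v:\load_{b-1}(v)>\Theta\}$ in $\mathcal S_b$. For large $\xi$ we have $\Theta\ge6L_{b-1}$. Claim~\ref{clm:emp} then gives $\load_{b-1}(U_0)\le\frac12\load_{b-1}(U_0)+2M_b$, so $\load_{b-1}(U_0)\le4M_b$.

View $P_s$ as an amount of mass that lies on every vertex of the current interior of $s$. The initial mass $p_s^{b-1}$ is \emph{old}, unless the interior of $s$ after batch $b-1$ meets $U_0$. All other mass is \emph{new}. Every vertex carries at most $\Theta$ old mass. Order all mass by age, with the old mass first and ties broken in a fixed way.

The total new mass $X$ is at most $4M_b$ plus the sum of $P_s$ over the affected samples. The chain is determined by the ordered list of promotions, and there are at most $M^{t'}$ lists of length $t'$. For each fixed list, apply Lemma~\ref{lem:key} and \eqref{eq:chernoff} with $x=O((t'+1)\log n)$. By a union bound, w.h.p.\ at all moments,
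\begin{equation}\label{eq:X}
X\le\tO(16^h)\cdot L_{b-1}(t'+M_b).
\end{equation}

\emph{Interiors contain few vertices of high rank.} W.h.p., at all moments and for all $q$, every interior contains $O(\pi_q^{-1}\log n)$ vertices of rank at least $q$. For $q=0$, this holds because $\pi_0=1/\ell$. For $q\ge1$, fix a prefix of a list. Each of its vertices that reaches rank $q$ is promoted with probability $\pi_q$. So the first $k$ of them all remain unpromoted with probability at most $(1-\pi_q)^k$. An interior is the union of two prefixes without terminals, and a union bound over prefixes gives the statement.

\emph{Charging.} When a vertex is raised from rank $q$ to rank $q+1$, it carries more than $(q+2)\Theta$ mass. It charges the youngest $\Theta$ of this mass, all of which is new.

Fix $q$ and a particle $a$ of new mass, belonging to a sample $s$. Let $v_1,\dots,v_k$ be the vertices that charge $a$ when they are raised to rank $q+1$, in this order. Consider the moment just before $v_1$ is raised. Interiors only shrink, so every $v_j$ is in the interior of $s$ at this moment. When $v_j$ is raised, it carries more than $(q+1)\Theta$ mass that is older than $a$. This mass already exists and lies on $v_j$ at the moment we consider. If $v_j$ had rank less than $q$ then, it would be a violator of lower rank than $v_1$, contrary to the choice of $v_1$. Hence $v_1,\dots,v_k$ all have rank at least $q$ at that moment, and $k=O(\pi_q^{-1}\log n)$.

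It follows that the number $n_{q+1}$ of vertices that have reached rank $q+1$ satisfies
\[
n_{q+1}\le O(\pi_q^{-1}\log n)\cdot X/\Theta .
\]
By \eqref{eq:chernoff}, applied to every initial sequence of the coins for each rank, w.h.p.\ at most $2\pi_{q+1}n_{q+1}+O(\log n)$ of these vertices were promoted on reaching that rank. Since $\pi_{q+1}\le2\pi_q$, summing over $q$ gives $t'\le\tO(X/\Theta+1)$.

Recall that $\Theta=\xi L_{b-1}/(2q^*+3)$. By \eqref{eq:X}, a large enough $\xi=\tO(16^h)$ yields $t'\le t'/2+\tO(M_b)$. Thus $t'=\tO(M_b)$ and $X/\Theta=\tO(M_b)$. The number of iterations is $\sum_qn_{q+1}=\tO(\ell M_b)$.
\end{proof}

\begin{proof}[Proof of Invariant~\ref{inv}]
For $b=0$, there are at most $\frac32M\sigma$ samples, each of importance $\eta/\sigma$. So the total load is at most $3M\eta\ell=M_1$.

For $b\ge1$, assume the invariant for $b-1$. For every fixed set of $t'$ promoted vertices and every nonempty $U$, apply the second inequality of \eqref{eq:chernoff} to $\mathcal S_b$ with $x=O((|U|+t')\log n)$. By a union bound, w.h.p.\ the resulting inequality holds for the actual promotions and all $U$. With \eqref{eq:end}, it reads
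\[
\eload_b(U)\le2(q^*+1)\Theta|U|+O(\delta\log n)(|U|+t').
\]
By Claim~\ref{clm:promote}, $t'=\tO(M_b)$, with an exponent that does not depend on $C$. Since $\delta=1/(K\log^Cn)$, the last term is at most $|U|+M_b/K$. Finally, $2(q^*+1)\Theta+1\le L_b$ and $M_b/K=M_{b+1}$.
\end{proof}

\subsection{Analyzing the Main Algorithm}

In the first two lemmas, we condition on the history. It is independent of $\mathcal S_0$ and the thresholds.

\begin{lemma}\label{lem:acc}
W.h.p., $L_H\approx_{2\eps}\SC(G^b,T_b)$ after batch $b$.
\end{lemma}
\begin{proof}
W.h.p.\ no sample of $\mathcal S_0$ is cut off, so we may analyze $H$ as if the lists had unbounded length. Let $B=\SC(G^b,T_b)$. Let $X_s$ be the Laplacian of the edge that $s$ contributes, or $0$ if there is none.

Since $\rho p_s^b\le1$, averaging over $\theta_s$ replaces the conductance $c_s/(\rho p_s^b)$ by $c_s$. Consider a $T_b$-excursion $\omega$ of $G^b$ with at least two edges. Let $i$ be the smallest class on it, and let $N$ be its number of class-$i$ traversals. Its inner vertices have the same edges in $G$ and $G^b$. It can arise as an unflagged piece only from a root of class $i$.

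For each of the $N$ positions, each of the $\sigma$ samples of the edge $e$ at that position produces $\omega$, up to reversal and with its root at that position, as an unflagged piece with probability $\mu_{G^b}(\omega)/w_e$. The conductance of this piece is $w_e/(\sigma N)$. So $\omega$ and its reversal together receive expected conductance $\mu_{G^b}(\omega)$. Excursions with one edge appear in $H$ exactly. By Fact~\ref{fact:exc}(a), $\E L_H=B$.

If $s$ contributes an edge $(u,v)$, then $A_i^b\subseteq G^b$ and Claim~\ref{clm:imp}(1) give
\[
X_s\preceq\frac{c_sR_{G^b}(u,v)}{\rho p_s^b}\,B\preceq\frac{2\cdot16^h}{\rho}\,B .
\]
The matrix Bernstein inequality and the choice of $\rho$ complete the proof.
\end{proof}

\begin{lemma}\label{lem:rec}
W.h.p., batch $b$ makes $\tO(\rho L_bM_b)$ changes to $H$.
\end{lemma}
\begin{proof}
There are $\tO(M_b)$ new terminals, and hence $\tO(M_b)$ changes to the vertices and the exact edges of $H$. Consider the chain that consists of $T_b$ alone. The edge of a sample $s$ changes only if $s$ is affected and $\theta_s\le\rho P_s$. By Lemma~\ref{lem:key}, the expected number of such samples is $\tO(\rho16^hL_{b-1}M_b)\le\tO(\rho L_bM_b)$. The samples are independent, so \eqref{eq:chernoff} applies.
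\end{proof}

\begin{lemma}\label{lem:time}
W.h.p., batch $b$ takes time $M_b\poly(K\tau)$.
\end{lemma}
\begin{proof}
Batch $1$ generates all samples in time $M\poly(K\tau)=M_1\poly(K\tau)$, by Claim~\ref{clm:generate}. For each family still in use and each vertex, we store the samples whose interior contains the vertex. With each active sample we also store the current value of $D_i$ on its ends. For $\mathcal S_b$, we keep the non-terminals of each rank in a heap ordered by $z$. Before batch $b$, this is a single heap ordered by load.

For $b\ge2$, a sample needs attention only if its interior contains a new terminal, or if it is active and an end of its piece lies in $B_b$. In the second case, its interior contains a neighbor of $B_b$. So its interior meets a set $U$ of $M_b\poly(K\tau)$ vertices. Every importance is at least $\eta/\sigma$. By Claim~\ref{clm:emp}, there are thus at most
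\[
(\sigma/\eta)\,(3L_{b-1}|U|+2M_b)=M_b\poly(K\tau)
\]
such samples per family. Each is processed at most $2\ell+1$ times, since its interior shrinks every time but the first, and each time costs $\poly(K\tau)$. Lemma~\ref{lem:est} and Claim~\ref{clm:promote} bound the remaining work.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reducer}]
We have $\tO(\rho L_h)=\eps^{-2}(2^h\log n)^{O(h)}$, which determines $\tau$. Items 1 and 2 follow from Lemmas~\ref{lem:acc}, \ref{lem:rec} and \ref{lem:time} and the reduction to degree three. That reduction widens the range of conductances by a factor $\poly(n)$. By Claim~\ref{clm:generate} and $\eta/\sigma\le p_s^b\le1$, each conductance $c_s/(\rho p_s^b)$ is within a factor $\poly(n)$ of that of its root. This gives item 3.
\end{proof}

\subsection{The Hierarchy and its De-amortization}\label{sec:deamort}

We return to the input graph $G$ of Theorem~\ref{thm:main}. Let
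\[
h=\lceil\log^{1/4}n\rceil,\qquad K=\lceil(n+m)^{1/h}\rceil,\qquad k_b=4K^{h-b}.
\]
All reducers use accuracy $\eps/h$. Then $K$ and $\tau^h$ are both $2^{O(\log^{3/4}n)}$.

\begin{lemma}\label{lem:stack}
There is a data structure that starts from a graph $G$ of size at most $k_0$ and accepts $h$ batches of sizes at most $k_1,\dots,k_h$. For some $\gamma_0=2^{O(\log^{3/4}n)}$, w.h.p.\ it processes batch $b$ in time $k_b\gamma_0$ and returns a graph $H_b$ with $\SC(H_b,Q)\approx_\eps\SC(G,Q)$, where $Q$ is the set marked in that batch.
\end{lemma}
\begin{proof}
Let $H_0=G$. When batch $j$ arrives, we first attach a new reducer to the current graph $H_{j-1}$, with $M=\tau^{j-1}k_{j-1}$, and call its output $H_j$. We then pass the batch through reducers $1,\dots,j$ in order.

By induction, batch $b\ge j$ reaches reducer $j$ with size at most $\tau^{j-1}k_b=M/K^{b-j+1}$, and leaves it with size at most $\tau^jk_b$. In particular, $H_j$ has size at most $\tau^jk_j$ after batch $j$, as reducer $j+1$ requires. The input of a reducer is independent of its own random bits. The ratio between conductances stays $n^{O(h)}\le2^{O(\log^2n)}$. So Theorem~\ref{thm:reducer} applies at every level. The errors add up to at most $\eps$, and the time is at most $hk_b\tau^h\poly(K\tau)$.
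\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:oracle}]
We store memory in a search tree with path copying \cite{DSST89}. A state can then be copied in constant time, at a logarithmic cost per memory access. A \emph{version of depth $b$} is a state of the structure from Lemma~\ref{lem:stack} after $b$ batches. A version of depth $0$ is a snapshot of $G$. We abandon any batch that exceeds its time bound, and allow answers that depend on it to be arbitrary.

\emph{Updates.} At initialization, we build one version of each depth $0,\dots,h-1$, using empty batches. Let $x_b=k_{b+1}/4$. After every $x_b$ updates, we start to build a version of depth $b$ for the current graph, and we spread the work over the next $x_b$ updates. The newest finished version of depth $b$ is therefore never more than $2x_b=k_{b+1}/2$ updates behind.

For $b=0$, the new version is a snapshot. For $b\ge1$, we copy the newest finished version of depth $b-1$, and give it the at most $k_b/2$ updates it has not seen as its $b$-th batch. The work per update is $\tO(\sum_bk_b\gamma_0/x_b)=\tO(K\gamma_0)$.

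\emph{Queries.} Consider a query with $k$ hypothetical updates and a nonempty set $Q$, and let $a=|Q|+k$. If $a>k_1/2$, then $n+m<2Ka$, and we return $G'$ itself. Otherwise, let $b\le h$ be maximal with $a\le k_b/2$, so that $k_b=O(Ka)$. We copy the newest finished version of depth $b-1$. We give it one batch consisting of the updates it has not seen, the hypothetical updates, and the marks of $Q$, and return $H_b$. This takes time $\tO(aK\gamma_0)$.

The answer depends on a single sequence of at most $h$ batches, and these are determined by the oblivious adversary. By Lemma~\ref{lem:stack}, it is correct w.h.p. This proves Theorem~\ref{thm:oracle}.

For Theorem~\ref{thm:main}, we query $Q=\{u,v\}$ with accuracy $\eps/2$. The returned graph has size $2^{O(\log^{3/4}n)}$, and we compute the resistance in it by Gaussian elimination.
\end{proof}

For general $\eps\ge n^{-o(1)}$, let $h\le\log^{1/4}n$ tend to infinity slowly enough that $h\log(1/\eps)=o(\log n)$. Then $K$ and $\tau^h$ are $n^{o(1)}$, and the same proof applies.

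\subsection{Towards Polylogarithmic and Adaptive Bounds}

Two features of the connectivity algorithm of \cite{MP25} remain out of reach. First, it forwards only one deletion per level, whereas our recourse is multiplied from level to level. A polylogarithmic bound would need a level that can absorb the changes made by the previous one without turning their endpoints into terminals. Second, an adversary who sees $H$ can delete exactly the sampled walks. Handling such an adversary would require resampling them within the budget of a single batch.

\end{document}
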